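\documentclass[10pt]{amsart}

\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\,\mathrm d}

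\title[RSB in a uniform field in three dimensions]{RSB in a uniform field: a de Almeida--Thouless phase for the Edwards--Anderson model on a three-dimensional lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a short-range Ising spin glass in three dimensions can break replica symmetry in a uniform magnetic field. For every $d\geq3$ we construct a $\Z^d$-periodic graph and consider the Edwards--Anderson model on it, with i.i.d.\ Gaussian couplings. For an interval of temperatures and all sufficiently weak nonzero fields, the overlap does not concentrate, the spin-glass susceptibility is proportional to the volume, and the Gibbs measure is not unique. The graph is assembled from finite Sherrington--Kirkpatrick models and has very large degree. The cubic lattice is not covered.
\end{abstract}

\maketitle

\noindent\textbf{Authorship.} This manuscript was written by an AI system. It has not been refereed or formally verified.

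\tableofcontents

\section{Introduction}
\label{sec:introduction}

The Edwards--Anderson (EA) model \cite{EA} places independent random couplings on the edges of a lattice. Its mean-field version, the Sherrington--Kirkpatrick (SK) model \cite{SK}, is now understood in detail. At zero field it has full replica symmetry breaking (RSB) at every subcritical temperature \cite{LopattoFRSB} and at zero temperature \cite{Chen}. In a uniform field, replica symmetry fails below the de Almeida--Thouless line \cite{AT,Toninelli} and holds above it \cite{LopattoAT}.

Whether any of this survives in finite dimension has been disputed for forty years, and the dispute is sharpest in a field. Mean-field theory predicts a spin-glass phase there, although no symmetry is left to break. The droplet theory \cite{FisherHuse} predicts that an arbitrarily weak field destroys the phase in every finite dimension. Renormalization-group arguments have been used to exclude it for $d\leq6$ \cite{MooreBray}. We show that such a phase exists on a suitable lattice in every dimension $d\geq3$.

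A \emph{$\Z^d$-periodic graph} is a connected, locally finite simple graph $\cG$ on which $\Z^d$ acts freely by automorphisms, with finitely many orbits. For $L\in\{4,8,16,\ldots\}$, let $(V_L,E_L)$ be the quotient of $\cG$ by $L\Z^d$. With independent standard Gaussian variables $J_{uv}$ and $h\in\R$, define
\begin{equation}
 H(\sigma):=\sum_{uv\in E_L}J_{uv}\sigma_u\sigma_v+h\sum_{v\in V_L}\sigma_v,
 \qquad \sigma\in\{-1,1\}^{V_L}.
 \label{eq:H}
\end{equation}
Brackets $\langle\cdot\rangle$ denote the average over independent samples $\sigma,\tau$ from the measure proportional to $e^{\beta H}$. Their overlap is $R:=|V_L|^{-1}\sum_v\sigma_v\tau_v$.

We first record the mean-field input. Let
\begin{equation*}
 P_*:=\lim_{N\to\infty}N^{-3/2}\,\E\max_{\sigma\in\{-1,1\}^N}\sum_{i<j}J_{ij}\sigma_i\sigma_j .
\end{equation*}

\begin{theorem}[The SK ground state \cite{AuffingerChen,Chen}]
\label{thm:SK}
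The constant $P_*$ is the minimum of the zero-temperature Parisi functional, and the unique minimizer is strictly increasing on $[0,1)$.
\end{theorem}

The functional equals $\sqrt{2/\pi}$ at the zero function, so
\begin{equation}
 P_*<\sqrt{2/\pi}.
 \label{eq:Pstar}
\end{equation}
This consequence, which also follows from \cite{ACZ}, is all that we use. Our main result is the following.

\begin{theorem}[A spin-glass phase in a uniform field]
\label{thm:main}
Let $d\geq3$ and $0<\beta_1<1/2$. There exist a $\Z^d$-periodic graph $\cG$ and constants $h_0,c>0$ such that the following hold whenever $\beta_1\leq\beta\leq1/2$ and $0<|h|\leq h_0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item Replica symmetry is broken: for every $L$,
\begin{equation*}
 \E\bigl[\langle R^4\rangle-\langle R^2\rangle^2\bigr]\geq c .
\end{equation*}
\item The spin-glass susceptibility is extensive: for every $L$,
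\begin{equation*}
 \frac1{|V_L|}\sum_{u,v\in V_L}\E\bigl(\langle\sigma_u\sigma_v\rangle-\langle\sigma_u\rangle\langle\sigma_v\rangle\bigr)^2\geq c\,|V_L| .
\end{equation*}
\item Almost surely, the model on $\cG$ has more than one Gibbs measure.
\end{enumerate}
\end{theorem}

Part (i) concerns thermal fluctuations of $R^2$ within a sample. It therefore cannot be explained by a remnant of the spin-flip symmetry.

The graph is built from copies of a finite graph whose pair interactions imitate the random energy model. A \emph{REM table} on $k$ spins is an even random function $G$ on $\{-1,1\}^k$ whose $2^{k-1}$ values are independent standard Gaussian variables. Write $\osc f:=\max f-\min f$.

\begin{theorem}[Pair interactions simulate the random energy model]
\label{thm:gadget}
Let $k\geq2$, $\eta>0$, $\lambda_0\geq1$, and let $I\subset(0,\infty)$ be compact. There is a finite connected simple graph $\cH$ with $k$ pairwise nonadjacent vertices, called terminals, with the following property. For i.i.d.\ standard Gaussian couplings on $\cH$, put
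\begin{equation*}
 T(\omega):=\log\sum_{\sigma=\omega\text{ on the terminals}}\exp\Bigl(\beta\sum_{uv}J_{uv}\sigma_u\sigma_v\Bigr),
 \qquad\omega\in\{-1,1\}^k .
\end{equation*}
For every $\beta\in I$ there are $\lambda\geq\lambda_0$ and a coupling with a REM table $G$ such that $\E\osc(T/\lambda-G)\leq\eta$.
\end{theorem}

\begin{remark}[The transition]
At fixed $\beta$, the Gibbs measure on any periodic graph is almost surely unique for large $|h|$, by disagreement percolation \cite{BergMaes}. So the model of Theorem~\ref{thm:main} has a phase transition as the field increases. The values $\beta\leq1/2$ are low temperatures for $\cG$, because its degree is large.
\end{remark}

\begin{remark}[What is not proved]
The theorem says nothing about the nearest-neighbor graph of $\Z^d$. It shows that dimension, finite range and the form \eqref{eq:H} of the Hamiltonian do not by themselves exclude a de Almeida--Thouless phase. The range of temperatures is arbitrarily wide but does not reach $\beta=\infty$. We do not identify the overlap distribution, and we do not claim that the symmetry breaking is full.
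\end{remark}

The closest rigorous results are recent. Franz \cite{Franz} and Franz, Parisi and Ricci-Tersenghi \cite{FPR} proved RSB in a Gaussian random field for one-dimensional and hierarchical models with power-law interactions. Their proofs use the long-range couplings at every scale and do not allow a uniform field. Aronow, Lopatto, Marinari and Parisi \cite{ALMP} identified the law of local overlaps of the EA model on $\Z^d$ as $d\to\infty$, also in a Gaussian field, and left open what happens at large distances for fixed $d$. Local overlaps in the Kac limit were studied earlier in \cite{FranzToninelli}. Pei \cite{Pei} proved spin-glass order on Migdal--Kadanoff lattices. We know of no earlier short-range, finite-dimensional Ising spin glass for which RSB in a nonzero field has been proved.

The proof is a Peierls argument for two replicas. Suppose that they nearly agree just outside a region $A$ and disagree just inside it. Then the second replica sees almost fresh disorder on $\partial A$, so it does no better in $A$ than it would with an arbitrary boundary condition. On the other hand, an equilibrium boundary condition beats an arbitrary one by a multiple of $|\partial A|$. To see this, one must cancel the volume terms exactly without knowing the free energy. We do so by splitting the information that a sample carries about the disorder into a sum of local terms. It follows that two replicas agree almost everywhere or almost nowhere. A local change of the disorder then shows that both alternatives occur.

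\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:gadget} proves Theorem~\ref{thm:gadget}. Section~\ref{sec:lattice} constructs $\cG$, and Section~\ref{sec:walls} proves Theorem~\ref{thm:main}. Three technical lemmas are proved in Appendix~\ref{app:technical}. Appendix~\ref{app:relations} credits the ideas taken from earlier work.

A law on $\R^n$ is called \emph{$1$-log-concave} if its density is $e^{-|x|^2/2-V(x)}$ with $V$ convex and possibly infinite. This class is closed under taking marginals and under conditioning on convex sets. Under such a law, the covariance is at most the identity, and a $1$-Lipschitz function exceeds its mean by $t$ with probability at most $e^{-t^2/2}$; see \cite{BrascampLieb,BGL}.

\section{Simulation of the random energy model}
\label{sec:gadget}

\subsection{Realizable functions}

A \emph{network} is a finite graph with independent centered Gaussian couplings and fields, of arbitrary variances, and with some vertices designated as terminals. Its \emph{table} is the function of the terminal spins obtained by maximizing the Hamiltonian over the other spins. We consider random functions modulo random additive constants. Such a function is \emph{realizable} if its law is a limit of laws of tables in the quadratic Wasserstein distance.

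Realizability is preserved by positive multiples, independent sums, limits, fixing a terminal to $+1$, and maximizing over a terminal. The law of a realizable function is invariant under flipping any terminal, so its nonconstant Fourier--Walsh coefficients are centered and uncorrelated. By the central limit theorem, the Gaussian function with the same covariance is also realizable. We call it the \emph{Gaussian version}.

\begin{lemma}[Perturbation of a maximum]
\label{lem:max}
Let $F(z):=\max_\alpha(a_\alpha+v_\alpha\cdot z)$ be a finite maximum, where the $v_\alpha$ are unit vectors and the $a_\alpha$ are square-integrable random variables. Independently of these, let $z,z_s\sim N(0,KI)$ be jointly Gaussian with cross-covariance $(K-s)I$, where $0\leq s\leq K$. Put
\begin{equation*}
 u(s):=\E\,\nabla F(z)\cdot\nabla F(z_s)
 \quad\text{and}\quad
 \chi:=K^{-1}\E\,z\cdot\nabla F(z).
\end{equation*}
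Then $u$ is nonnegative and nonincreasing, and
\begin{equation}
 \tfrac12\E\bigl(F(z)-F(z_s)\bigr)^2=\int_0^su
 \quad\text{and}\quad
 1-u(s)\leq2\chi\sqrt s .
 \label{eq:max}
\end{equation}
\end{lemma}

\begin{proof}
Let $F_s$ be the convolution of $F$ with $N(0,sI)$, and let $y\sim N(0,(K-s)I)$. Then $\E F(z)F(z_s)=\E F_s(y)^2$ and $u(s)=\E|\nabla F_s(y)|^2$. By the heat equation, their derivatives in $s$ are $-u(s)$ and $-\E\|\nabla^2F_s(y)\|_{\rm HS}^2$. The Hessian of $F_s$ is positive semidefinite. By Gaussian integration by parts, its operator norm is at most $s^{-1/2}$ and its expected trace is $\chi$. Hence $0\leq-u'(s)\leq\chi s^{-1/2}$, while $u(0)=1$.
\end{proof}

\subsection{Sensitivity of the SK ground state}

The next lemma says that a perturbation of bounded total variance moves the SK ground state macroscopically.

\begin{lemma}
\label{lem:SK}
There are absolute constants $c_1,C_1>0$ with the following property. For every $K\geq2$ there is $N$ such that the function
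\begin{equation}
 F(z):=N^{-1/2}\max_{\sigma\in\{-1,1\}^N}\Bigl(\sum_{i<j}J_{ij}\sigma_i\sigma_j+z\cdot\sigma\Bigr)
 \label{eq:F-SK}
\end{equation}
satisfies $u(1)\leq1-c_1$ and $\chi\leq C_1$, in the notation of Lemma~\ref{lem:max}.
\end{lemma}

\begin{proof}
Let $E(N,K):=\sqrt N\,\E F(z)$ with $z\sim N(0,KI)$. For fixed $K$ we have $E(N,K)\sim P_*N^{3/2}$. Put
\begin{equation*}
 \Delta(N,K):=\frac{E(N+1,K)-E(N,K)}{\sqrt N},\qquad
 \Delta'(N,K):=\frac{E(N,K+1)-E(N,K)}{\sqrt N}\geq0 .
\end{equation*}
Let $z'\sim N(0,I)$ be the couplings of an added spin, and set $Y_K:=\frac12(F(z+z')-F(z-z'))$. Discard the field on the added spin by Jensen's inequality, and use $\max\{a,b\}=\frac12(a+b)+\frac12|a-b|$. This gives
\begin{equation}
 \Delta(N,K)\geq\Delta'(N,K)+\E|Y_K| .
 \label{eq:cavity}
\end{equation}

For two configurations with overlap $q$, the increment of $z'\cdot\sigma$ has variance $2N(1-q)$. That of $N^{-1/2}\sum J_{ij}\sigma_i\sigma_j$ has the smaller variance $N(1-q^2)$. By the Sudakov--Fernique inequality, raising $K$ by one therefore gains at least as much as multiplying the couplings by $\sqrt{1+1/N}$. Evaluating at the old maximizer gives
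\begin{equation}
 \Delta'(N,K)\geq P_*/2-o(1)\qquad\text{as }N\to\infty .
 \label{eq:SF}
\end{equation}

Let $\kappa:=\sqrt{2/\pi}-P_*$, which is positive by \eqref{eq:Pstar}. Summing over $N$ shows that
\begin{equation*}
 \liminf_{N\to\infty}\Bigl(\Delta(N,K-1)+\tfrac\kappa4\Delta(N,K)\Bigr)\leq\tfrac32\bigl(1+\tfrac\kappa4\bigr)P_*\leq\tfrac32P_*+0.3\kappa .
\end{equation*}
By \eqref{eq:cavity} and \eqref{eq:SF}, some $N$ then satisfies $\E|Y_{K-1}|\leq P_*+\kappa/2$ and $\Delta'(N,K)\leq C$, with $C$ absolute. Since $\E F(z)$ is convex in $\sqrt K$, we have $\Delta'(N,K)\geq\sqrt K(\sqrt{K+1}-\sqrt K)\chi\geq\chi/3$. This bounds $\chi$.

Now take $z\sim N(0,(K-1)I)$ and let $v:=\E_{z'}\nabla F(z+z')$. Then $|v|\leq1$ and $\E|v|^2=u(1)$. As a function of $z'$, the difference $Y_{K-1}-v\cdot z'$ is the odd part of $F(z+z')-v\cdot z'$. By the Poincar\'e inequality its conditional variance is at most $1-|v|^2$. Thus
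\begin{equation*}
 \sqrt{2/\pi}-\kappa/2\geq\E|Y_{K-1}|\geq\sqrt{2/\pi}\,u(1)-\sqrt{1-u(1)},
\end{equation*}
which bounds $1-u(1)$ from below.
\end{proof}

\subsection{Probes}

A \emph{$(C,\rho)$-probe on $n$ bits} is a realizable Gaussian function $U(\omega)+wY(\omega)$ of $(\omega,w)\in\{-1,1\}^n\times\{-1,1\}$ such that
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item $\E Y(\omega)^2=1$, and $0\leq\E Y(\omega)Y(\omega')\leq\rho$ whenever $\omega\neq\omega'$;
\item $\E(U(\omega)-U(\omega'))^2\leq C$ whenever $\omega$ and $\omega'$ differ in one bit.
\end{enumerate}
The functions $U$ and $Y$ are independent. We normalize $U$ to have zero constant coefficient.

\begin{lemma}
\label{lem:probe}
For every $\rho>0$ there is $C$ such that a $(C,\rho)$-probe on $n$ bits exists for every $n$.
\end{lemma}

\begin{proof}
Fix $s_0>0$ with $2C_1\sqrt{2s_0}\leq c_1/2$. Apply Lemma~\ref{lem:SK} with $K=2(n+s_0)$, and substitute in \eqref{eq:F-SK} the field
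\begin{equation*}
 z=\sum_{i=1}^n\omega_i\xi_i+\sqrt{s_0}\,w\,\xi_*+\sqrt{n+s_0}\,\xi_0,
\end{equation*}
where the $\xi$'s are independent standard Gaussian vectors. The result is the table $U(\omega)+wY(\omega)$ of a network. If $\omega$ and $\omega'$ differ in $D$ bits, then \eqref{eq:max} gives
\begin{equation*}
 \E Y(\omega)Y(\omega')=\frac12\int_{2D}^{2D+2s_0}u .
\end{equation*}
This is at least $s_0(1-c_1/2)$ for $D=0$, and it lies in $[0,s_0(1-c_1)]$ for $D\geq1$. Also $\E(U(\omega)-U(\omega'))^2\leq4$ for $D=1$. The normalized Gaussian version is a probe with $\rho=1-c_1/2$ and an absolute constant $C$.

Given a $(C,\rho)$-probe, join a new terminal $w'$ to $w$ by a standard Gaussian coupling $J$ and maximize over $w$. The result is
\begin{equation*}
 U+|Y+Jw'|=U'+w'Y',\qquad Y'=\tfrac12\bigl(|Y+J|-|Y-J|\bigr).
\end{equation*}
Given $J$, the variable $Y'$ is a bounded odd function of $Y$. By its Hermite expansion, the correlations of $Y'$ lie in $[0,a\rho+(1-a)\rho^3]$, with an absolute constant $a<1$. An increment of $U'$ is bounded by the sum of the absolute increments of $U$ and $Y$. So the normalized Gaussian version is again a probe, with a constant that does not depend on $n$. Iteration drives $\rho$ to zero.
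\end{proof}

\begin{lemma}
\label{lem:large-chi}
For every $\rho\in(0,1/2]$ and $\chi_0>0$ there is a probe with correlation bound $\rho$ such that the maximizer $\hat\omega$ of $U+Y$ satisfies $\E Y(\hat\omega)\geq\chi_0$.
\end{lemma}

\begin{proof}
Take $C=C(\rho)$ from Lemma~\ref{lem:probe}. Constants below may depend on $C$.

\smallskip
\noindent\emph{Step 1: Making $U$ almost linear.}
Take a probe on $n'=4^r$ bits. Let $c_S$ be the variances of the Fourier--Walsh coefficients of $U$. By (b), $\sum_{S\ni i}c_S\leq C/4$ for each $i$. Keep a uniformly random set of $n$ bits and fix the others to $+1$. The variance of the part of $U$ of degree at least two then has expectation at most
\begin{equation*}
 \sum_Sc_S\min\{1,t_S^2\}=n\sum_S\frac{c_S|S|}{n'}\min\{t_S,t_S^{-1}\},\qquad t_S:=\frac{n|S|}{n'} .
\end{equation*}
The sum of $\min\{t_S,t_S^{-1}\}$ over $n=2^j$, $r\leq j<2r$, is at most $4$. So for some $n\geq2^r$ and some choice of bits, this variance is at most $Cn/r$. After adding independent fields, we obtain a probe with
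\begin{equation*}
 U(\omega)=\sqrt C\,\xi\cdot\omega+U_2(\omega),\qquad\Var U_2(\omega)\leq Cn/r,
\end{equation*}
where $\xi\sim N(0,I_n)$ is independent of $U_2$. In particular $\max|U_2|=O(n/\sqrt r)$, both in expectation and with probability $1-e^{-n}$.

\smallskip
\noindent\emph{Step 2: Comparison with a weak field.}
Fix a small $\vartheta>0$ and let $r\to\infty$. Let $\mathcal B$ be the Hamming ball of radius $\vartheta n$ around $\operatorname{sign}\xi$. Put $t:=1/(8\vartheta n)$, and let $\xi'$ be an independent copy of $\xi$. On $\mathcal B$, the increments of $\sqrt t\,\xi'\cdot\omega$ have variance at most one, and those of $Y$ have variance at least one. Given $U$, the Sudakov--Fernique inequality yields
\begin{equation*}
 \E\max(U+Y)\geq\E\max_{\mathcal B}\bigl(U+\sqrt t\,\xi'\cdot\omega\bigr).
\end{equation*}
With probability exponentially close to one, leaving $\mathcal B$ lowers $\xi\cdot\omega$ by at least $c\vartheta^2n$ from its maximum, while the other terms are $o(n)$. Removing the restriction to $\mathcal B$ therefore changes the right side by $o(1)$.

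The unrestricted maximum has the law of $\max(\sqrt{C+t}\,\xi\cdot\omega+U_2)$. Evaluate it at the maximizer $\omega^*$ of $U$, which satisfies $\E\,\xi\cdot\omega^*\geq n/2$ for large $r$. We obtain
\begin{equation*}
 \E Y(\hat\omega)\geq\E\max(U+Y)-\E\max U\geq\bigl(\sqrt{C+t}-\sqrt C\bigr)\frac n2-o(1)\geq\frac c\vartheta-o(1).
\end{equation*}
Choose $\vartheta$ small and then $r$ large.
\end{proof}

\subsection{Completion of the construction}

\begin{proposition}
\label{prop:REM}
For every $k$, a family of independent standard Gaussian variables indexed by $\{-1,1\}^k$ is realizable.
\end{proposition}

\begin{proof}
Fix a large $\chi$ and a small $\rho$, and take a probe from Lemma~\ref{lem:large-chi} with $\chi_*:=\E Y(\hat\omega)\geq\chi$. Put $\theta:=(\chi/\chi_*)^2$. Add $2k+1$ independent copies of the probe on the same bits $\omega$. Multiply one by $\sqrt{1-\theta}$ and the others by $\sqrt{\theta/2k}$. In $k$ of the latter, use terminals $\sigma_1,\ldots,\sigma_k$ in place of $w$. In all the other copies, fix $w=1$.

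The sum is $U_0(\omega)+\sqrt\theta\,Y_\sigma(\omega)$, where $U_0$ is independent of $(Y_\sigma)$ and each $Y_\sigma$ has the law of $Y$. If $\sigma$ and $\sigma'$ differ in $D$ places, then $Y_\sigma$ and $Y_{\sigma'}$ have correlation $1-D/k$. The function
\begin{equation*}
 \mathcal F(\sigma):=\max_\omega\bigl(\theta^{-1/2}U_0(\omega)+Y_\sigma(\omega)\bigr)
\end{equation*}
is realizable. Write $Y_\sigma(\omega)=v_\omega\cdot z$ with $z$ standard Gaussian, and apply Lemma~\ref{lem:max} with $K=1$. For fixed $\sigma$, the sum above has the law of $U+Y$. Gaussian regression shows that its maximizer $\hat\omega$ satisfies $\E Y_\sigma(\hat\omega)=\sqrt\theta\chi_*=\chi$, in agreement with the notation of that lemma. Thus
\begin{equation}
 \tfrac12\E\bigl(\mathcal F(\sigma)-\mathcal F(\sigma')\bigr)^2=\int_0^{D/k}u
 \quad\text{and}\quad
 \int_0^{1/k}u\geq\frac1{32\chi^2},
 \label{eq:variogram}
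\end{equation}
where the lower bound holds for $16\chi^2\geq k$.

We next show that $u$ is small on $[1/k,1]$. The event $\{\hat\omega=\omega\}$ is convex in the underlying Gaussian variables. Conditionally on it, $Y_\sigma(\omega)$ has mean $\chi$ for every $\omega$, by flip invariance. Hence $\PP(Y_\sigma(\hat\omega)\leq\chi/2)\leq e^{-\chi^2/8}$. Put $p_\omega:=\PP(\hat\omega=\omega\mid U_0)$. At most $e^{\chi^2/16}$ values of $\omega$ have $p_\omega>e^{-\chi^2/16}$. Each of them has $Y_\sigma(\omega)>\chi/2$ with conditional probability at most $e^{-\chi^2/8}$. Therefore
\begin{equation*}
 \PP\bigl(p_{\hat\omega}>e^{-\chi^2/16}\bigr)\leq2e^{-\chi^2/16}.
\end{equation*}
Let $\hat\omega_s$ be the maximizer for $z_s$. Hypercontractivity gives $\PP(\hat\omega=\hat\omega_s=\omega\mid U_0)\leq p_\omega^{1+s/2}$. So for $s\geq1/k$,
\begin{equation*}
 u(s)\leq\rho+\PP(\hat\omega=\hat\omega_s)\leq\rho+\E\,p_{\hat\omega}^{\,s/2}\leq\rho+3e^{-\chi^2/(32k)} .
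\end{equation*}
Let $\chi\to\infty$ with $\rho\chi^2\to0$. By \eqref{eq:variogram}, the variances of all the increments of $\mathcal F$ become asymptotically equal. The normalized Gaussian versions of $\mathcal F$ then converge, modulo constants, to an i.i.d.\ family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Apply Proposition~\ref{prop:REM} with $k-1$ terminals, and replace each field by a coupling to a $k$th terminal. We obtain a network without fields whose table is as close as we wish, modulo constants, to a REM table.

Replace each edge of variance $v$ by $\lfloor\ell v\rfloor$ paths of length two with standard Gaussian couplings. Summing over the midpoint of a path produces a constant and an effective coupling $\artanh(\tanh\beta J\tanh\beta J')$. This coupling is symmetric, with variance $\varsigma(\beta)^2>0$. Put $\lambda:=\varsigma(\beta)\sqrt\ell$. As $\ell\to\infty$, the total effective couplings divided by $\lambda$ converge to those of the network in Wasserstein distance, uniformly in $\beta\in I$. Replacing the sum over the remaining spins by a maximum changes $T/\lambda$ by $O(1/\lambda)$. This gives the required coupling.

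If $\eta$ is small, as we may assume, all terminals lie in one component. Otherwise $T$ would be invariant under flipping a proper nonempty subset of them. Discard the other components.
\end{proof}

\section{The lattice and the disorder seen from a sample}
\label{sec:lattice}

\subsection{The periodic graph}

Fix $d\geq3$ and $\beta_1$. We may assume $h>0$. We choose parameters in the order
\begin{equation*}
 \delta,\qquad k,\qquad \eta,\qquad\lambda_0,\qquad\cH,\qquad h_0,\qquad M .
\end{equation*}
Each is chosen in terms of $d$, $\beta_1$ and its predecessors, with $\delta,\eta,h_0$ small and $k,\lambda_0,M$ large. Constants $C,c$ depend only on $d$. Constants $C_*,c_*$ may depend on the parameters up to $\cH$, but not on $M,L,\beta,h$.

Put $\delta':=\delta/100$ and $\bar\delta:=-\delta\log\delta-(1-\delta)\log(1-\delta)$. A Hamming ball of radius $\delta M$ in $\{-1,1\}^M$ has at most $e^{\bar\delta M}$ points. Take $k>2+2/\delta'^2$. For $M\geq k$ there are $k$-element sets $I_j\subset\Z/M\Z$, indexed by $j\in\Z/M\Z$, such that $\{j,j+1\}\subset I_j$ and
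\begin{equation}
 \#\{j:I_j\cap D=\varnothing\}\leq\delta'M\qquad\text{whenever }|D|>\delta'M .
 \label{eq:disperser}
\end{equation}
Indeed, if the other elements of the $I_j$ are chosen at random, then \eqref{eq:disperser} fails with probability at most $4^M(1-\delta')^{(k-2)\delta'M}<1$.

Let $\cH$ be given by Theorem~\ref{thm:gadget}, with $2k$ terminals, error $\eta/2$ and $I=[\beta_1,1/2]$. We call the points of $\Z^d$ \emph{cells} and its edges \emph{bonds}. Each cell $x$ holds $M$ \emph{visible} vertices $(x,j)$. For each bond $(x,x+\mathbf e_i)$ and each $j$, attach a copy of $\cH$, called a \emph{block}. Its first $k$ terminals are $\{x\}\times I_j$ and its last $k$ terminals are $\{x+\mathbf e_i\}\times I_j$, in a fixed order. This defines the \emph{core}.

The graph $\cG$ is obtained by attaching $n_0$ leaves to every vertex of the core. It is $\Z^d$-periodic and invariant under permutations of the coordinates. The number $n_0$ comes from the next lemma, which is how we handle the uniform field.

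\begin{lemma}[The field produced by leaves]
\label{lem:field}
There is $n_0=n_0(\beta_1)$ with the following property. Let $\beta\in[\beta_1,1/2]$ and $0<b\leq1$. Let $\epsilon$ be a uniform sign and $J_1,\ldots,J_{n_0}$ standard Gaussian variables, all independent. Then the law of
\begin{equation*}
 \frac\epsilon{b\sqrt{n_0}}\Bigl(b+\sum_{i=1}^{n_0}\artanh(\tanh b\,\tanh\beta J_i)\Bigr)
\end{equation*}
is $1$-log-concave.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:field}.
\end{proof}

We now work on the torus $\T:=(\Z/L\Z)^d$. Summing over the leaves gives each core spin the field in parentheses above, with $b=\beta h$. Multiply the core spins by independent uniform signs, which changes neither overlaps nor squared covariances. The Gibbs measure of the core becomes
\begin{equation}
 \frac1{Z(g)}\exp\Bigl(\sum_fb_fg_f\sigma_f\Bigr).
 \label{eq:core}
\end{equation}
Here $f$ runs over the edges and vertices of the core, with $\sigma_{uv}:=\sigma_u\sigma_v$. The $g_f$ are independent, symmetric and $1$-log-concave, and we denote their joint law by $\nu$. The coefficient $b_f$ is $\beta$ for an edge and $\sqrt{n_0}\,\beta h$ for a vertex. We require the latter to be at most $1/4$.

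Cells and bonds are called \emph{units}. A cell owns its visible spins and their fields. A bond owns the nonterminal spins of its $M$ blocks, their fields, and the couplings of those blocks. Every unit owns at most $C_*M$ disorder variables. For a set $\mathcal U$ of units, $\cV(\mathcal U)$ denotes its spins and $g_{\mathcal U}$ its disorder. Sums over $f\in\mathcal U$ run over its disorder variables.

For a block $j$, let $e^{T_j}$ be its contribution to the weight in \eqref{eq:core} after summing over its nonterminal spins. Each field is at most $(n_0+1)\beta h$ in absolute value. So for small $h_0$, Theorem~\ref{thm:gadget} gives $\lambda\geq\lambda_0$ and
\begin{equation}
 \alpha_j+G_j\leq T_j/\lambda\leq\alpha_j+G_j+r_j,\qquad\E r_j\leq\eta .
 \label{eq:tables}
\end{equation}
Here $G_j$ is a REM table, $\alpha_j:=\min(T_j/\lambda-G_j)$ and $r_j:=\osc(T_j/\lambda-G_j)$. We generate $G_j$ from the disorder of the block and independent randomness, independently over the blocks. The variables $\alpha_j$ and $r_j$ are subgaussian with constant $C_*$.

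\subsection{Shared blocks and near-maximizers}

Two configurations \emph{share} a block if they agree on its $2k$ terminals up to a common sign, that is, if they use the same entry of $G_j$. For $s\in\{-1,1\}$, a cell is \emph{$s$-aligned} if the second configuration differs from $s$ times the first in at most $\delta M$ of its visible spins. A bond is $s$-aligned if both its cells are.

\begin{lemma}
\label{lem:shared}
Suppose that two configurations share more than $2\delta'M$ blocks of a bond. Then the bond is $s$-aligned for some $s$, even with $\delta'$ in place of $\delta$.
\end{lemma}

\begin{proof}
More than $\delta'M$ of the shared blocks have the same sign $s$. Their sets $I_j$ miss the set of disagreements with sign $s$ in each of the two cells. Apply \eqref{eq:disperser}.
\end{proof}

For a set $F$ of bonds, let $\Omega_F$ be the set of visible configurations on their endpoints. Put $m_F:=M|F|$, so that $|\Omega_F|\leq4^{m_F}$. Let $G(\omega):=\sum_jG_j(\omega)$, where the sum runs over the $m_F$ blocks of $F$.

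\begin{lemma}[There are few near-maximizers]
\label{lem:few}
Let $a:\Omega_F\to\R$ be deterministic and let $0<\varepsilon<1$. Put
\begin{equation*}
 \cN_\varepsilon:=\{\omega:(a+G)(\omega)\geq\max(a+G)-\varepsilon m_F\}.
\end{equation*}
Then $\E|\cN_\varepsilon|\leq\exp\bigl(C(\sqrt\varepsilon+\bar\delta)m_F\bigr)$.
\end{lemma}

\begin{proof}
Write $m=m_F$ and $t=\sqrt\varepsilon$. Let $E_\omega$ be the event that $\omega$ shares all but at most $tm$ blocks with a measurably chosen maximizer. On this event, all but at most $2t|F|$ bonds have more than half of their blocks shared. By Lemma~\ref{lem:shared}, for $M\geq1/\delta$,
\begin{equation*}
 \sum_\omega\1_{E_\omega}\leq2^{|F|}\,4^{2tm}\bigl(2e^{\bar\delta M}\bigr)^{2|F|}\leq e^{C(t+\bar\delta)m}.
\end{equation*}
Suppose that $\omega\in\cN_\varepsilon$, and add $t$ to each of the $m$ entries $G_j(\omega)$. Then $\omega$ beats every configuration from which it differs in more than $tm$ blocks, so $E_\omega$ occurs. The Cameron--Martin formula and H\"older's inequality give
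\begin{equation*}
 \PP(\omega\in\cN_\varepsilon)\leq\E\bigl[\1_{E_\omega}e^{tG(\omega)}\bigr]\leq\PP(E_\omega)^{1-t}e^{tm/2}.
\end{equation*}
Finally, $\sum_\omega\PP(E_\omega)^{1-t}\leq|\Omega_F|^t\bigl(\sum_\omega\PP(E_\omega)\bigr)^{1-t}$.
\end{proof}

\begin{lemma}[Blocks are frozen]
\label{lem:frozen}
Let $\varepsilon>0$. If $\eta$ is small and $\lambda_0$ is large, then two independent samples from \eqref{eq:core} share any given block with probability at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
Condition on the disorder outside the block. The terminal configurations fall into fewer than $4^k$ classes modulo sign. By \eqref{eq:tables}, the Gibbs weights of these classes are proportional to $e^{\lambda(a+G_j)}$ up to a factor $e^{\lambda r_j}$, where $a$ is now deterministic. Except with probability $(16^k+2)\sqrt\eta$, the two largest values of $a+G_j$ differ by at least $\sqrt\eta$ and $r_j\leq\sqrt\eta/2$. The best class then has weight at least $1-4^ke^{-\lambda\sqrt\eta/2}$.
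\end{proof}

\subsection{An additive decomposition of information}

Sample $\sigma$ from \eqref{eq:core} and put $X_f:=g_f\sigma_f$. By the symmetry of $\nu$, the configuration $\sigma$ is uniform and independent of $X$. The law $\mu$ of $X$ is given by
\begin{equation}
 \frac{\mathrm d\mu}{\mathrm d\nu}(x)=2^N\,\frac{\exp(\sum_fb_fx_f)}{Z(x)},
 \label{eq:planted}
\end{equation}
where $N$ is the number of core spins. Since $\log Z$ is convex, $\mu$ is $1$-log-concave.

\begin{lemma}[Local information]
\label{lem:info}
On an extension of the probability space there are random variables $\iota_f$ with the following properties, where $\iota(D):=\sum_{f\in D}\iota_f$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item We have $\sum_f\iota_f=\log\frac{\mathrm d\mu}{\mathrm d\nu}(X)$. The means $\E\iota_f$ are at most $2b_f^2$ and are invariant under the automorphisms of the core.
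\item If $p$ is a probability density with respect to the marginal $\nu_D$, then $\E[p(X_D)e^{-\iota(D)}]=1$.
\item If $|D|\leq K$ and $0<a\leq1$, then $\PP(|\iota(D)-\E\iota(D)|>aK)\leq C\exp(-ca^{5/2}K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix~\ref{app:info}.
\end{proof}

For a set $\mathcal U$ of units, define
\begin{equation}
 \zeta(\mathcal U):=\sum_{f\in\mathcal U}(b_fX_f-\iota_f)+|\cV(\mathcal U)|\log2 .
 \label{eq:zeta}
\end{equation}
This set function is additive. By \eqref{eq:planted} and (a), its value on the set of all units is $\log Z$.

\section{Exclusion of walls between replicas}
\label{sec:walls}

\subsection{Fluctuations along cuts}

For $A\subset\T$, let $\partial A$ be the set of bonds with exactly one end in $A$. Let $A^\circ$ consist of the cells of $A$ and the bonds with both ends in $A$, and put $\bar A:=A^\circ\cup\partial A$. Then $\bar A$ and $(A^c)^\circ$ partition the units. We call $A$ a \emph{cut} if $A$ and $A^c$ are both nonempty and connected. Throughout this section,
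\begin{equation*}
 m:=M|\partial A| .
\end{equation*}

The next lemma is the only place where $d\geq3$ is used.

\begin{lemma}[Chaining]
\label{lem:chaining}
Let $x,y\in\T$. At most $e^{Cn}$ cuts $A$ with $|\partial A|=n$ separate $x$ from $y$. Moreover, let $\Xi$ be a random function on the subsets of $\T$ with $\Xi(\varnothing)=\Xi(\T)=0$. Suppose that
\begin{equation}
 \PP\bigl(|\Xi(A)-\Xi(A')|>aMK\bigr)\leq C_*\exp(-c_*a^{5/2}MK)
 \label{eq:increments}
\end{equation}
whenever $|A\triangle A'|\leq K$ and $0<a\leq1$. Then the probability that $|\Xi(A)|>M|\partial A|$ for some cut separating $x$ from $y$ tends to zero as $M\to\infty$, uniformly in $L,x,y$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:chaining}.
\end{proof}

\subsection{The value of an equilibrium boundary condition}

Let $Z_A^\circ$ be the partition function of the units in $A^\circ$, which is the system in $A$ with free boundary conditions. Let $Z_A(\sigma)$ be the partition function of the units in $\bar A$, with the visible spins outside $A$ fixed to their values in $\sigma$. For a deterministic $\sigma$, define
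\begin{equation*}
 \Psi_A:=\E\bigl[\log Z_A(\sigma)\bigm|g_{A^\circ}\bigr].
\end{equation*}
By the symmetry of the couplings on $\partial A$, this does not depend on $\sigma$. It is the free energy available in $A$ under an arbitrary boundary condition.

\begin{lemma}[Gain from a free boundary]
\label{lem:free}
There is $c_0=c_0(d)>0$ such that, if $A$ is a cut and $B:=A^c$ has at least two cells, then
\begin{equation*}
 \E\log Z_B^\circ\geq\E\zeta(B^\circ)+(c_0\lambda-2)m .
\end{equation*}
\end{lemma}

\begin{proof}
Call a cell of $B$ a boundary cell if it touches $\partial A$. There are at least $|\partial A|/2d$ of them. Choose a bond in $B^\circ$ at each boundary cell, and let $F$ be the set of chosen bonds. Then $m/4d\leq m_F\leq m$. Let $\sigma$ be a sample from the full measure \eqref{eq:core}. Denote by $\sigma_B$ its restriction to $\cV(B^\circ)$, and by $\omega\in\Omega_F$ its restriction to the endpoints of $F$. Write $g_B:=g_{B^\circ}$, and let $S$ denote entropy.

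\smallskip
\noindent\emph{Step 1: The entropy of $\omega$ given $g_B$.}
The mutual information between $\sigma_B$ and $g_B$ is the relative entropy of $\mu_{B^\circ}$ with respect to $\nu_{B^\circ}$. By Lemma~\ref{lem:info}(b) and Jensen's inequality, it is at most $\E\iota(B^\circ)$. Hence
\begin{equation}
 S(\sigma_B\mid g_B)\geq|\cV(B^\circ)|\log2-\E\iota(B^\circ).
 \label{eq:entropy-B}
\end{equation}

Let $s_v\geq0$ be the entropy of $\sigma_v$ given $g$ and the preceding spins, averaged over all orderings of the core. Then
\begin{equation*}
 \sum_vs_v=S(\sigma\mid g)=N\log2-\sum_f\E\iota_f .
\end{equation*}
Let $W$ be the set of spins in $\cV(B^\circ)$ that do not belong to $\omega$. The Markov property and the chain rule give
\begin{equation}
 S(\sigma_B\mid\omega,g_B)=S(\sigma_W\mid\sigma_{W^c},g)\leq\sum_{v\in W}s_v .
 \label{eq:entropy-W}
\end{equation}

For a unit $a$, put $w_a:=|\cV(a)|\log2-\E\iota(a)-\sum_{v\in\cV(a)}s_v$. These numbers sum to zero. By symmetry, they equal a common value $w$ on the cells and $-w/d$ on the bonds. Since $B^\circ$ has $d|B|-|\partial A|/2$ bonds, their sum over $B^\circ$ is $w|\partial A|/2d$. Thus the volume terms cancel when we subtract \eqref{eq:entropy-W} from \eqref{eq:entropy-B}. The boundary cells are excluded from $W$, so, with $x$ any cell,
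\begin{equation}
 S(\omega\mid g_B)\geq\frac{|\partial A|}{2d}\Bigl(w+\sum_{v\in\cV(x)}s_v\Bigr)
 =\frac{|\partial A|}{2d}\bigl(M\log2-\E\iota(x)\bigr)\geq\frac m{4d}.
 \label{eq:area}
\end{equation}
The last inequality uses $\E\iota(x)\leq M/8$, from Lemma~\ref{lem:info}(a).

\smallskip
\noindent\emph{Step 2: From entropy to free energy.}
Let $\pi$ be the Gibbs measure with partition function $Z_B^\circ$. Its marginal on $\Omega_F$ is proportional to $\exp(\lambda a+\sum_jT_j)$. The sum runs over the blocks of $F$, and $a$ is independent of these blocks. Define $\cN_\varepsilon$ from $a$ as in Lemma~\ref{lem:few}. Fix $\varepsilon=\varepsilon(d)$ such that $\log2+\log\E|\cN_\varepsilon|\leq m/8d$ for small $\delta$ and large $M$.

The set $\cN_\varepsilon$ is determined by $g_B$ and independent randomness. So
\begin{equation*}
 S(\omega\mid g_B)\leq\log2+\log\E|\cN_\varepsilon|+2m\,\PP(\omega\notin\cN_\varepsilon),
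\end{equation*}
and \eqref{eq:area} gives $\PP(\omega\notin\cN_\varepsilon)\geq1/16d$. By \eqref{eq:tables},
\begin{equation*}
 -\log\pi(\omega)\geq\lambda\varepsilon m_F\1_{\{\omega\notin\cN_\varepsilon\}}-\lambda\sum_jr_j .
\end{equation*}
For $\eta\leq\varepsilon/32d$, it follows that $\E[-\log\pi(\omega)]\geq c_0\lambda m$ with $c_0:=\varepsilon/(128d^2)$.

Finally, $\log Z_B^\circ=\sum_{f\in B^\circ}b_fX_f-\log\pi(\sigma_B)$. Given $\omega$, the measure $\pi$ coincides with the true conditional law of $\sigma_B$. Therefore
\begin{equation*}
 \E\log Z_B^\circ=\sum_{f\in B^\circ}b_f\E X_f+\E[-\log\pi(\omega)]+S(\sigma_B\mid g_B)-S(\omega\mid g_B).
\end{equation*}
Use \eqref{eq:entropy-B} and $S(\omega\mid g_B)\leq2m$.
\end{proof}

\begin{proposition}[Equilibrium boundary conditions are better]
\label{prop:lower}
Let $x,y\in\T$, and let $\sigma$ be a sample from \eqref{eq:core}. With probability tending to one as $M\to\infty$, uniformly in $L,x,y$, every cut $A$ that separates $x$ from $y$ and has $|A^c|\geq2$ satisfies
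\begin{equation*}
 \log Z_A(\sigma)\geq\Psi_A+(c_0\lambda-4)m .
\end{equation*}
\end{proposition}

\begin{proof}
The quantity $2^{|\cV(\bar A)|}\exp(\sum_{f\in\bar A}b_fX_f)/Z_A(\sigma)$ is a function of $X_{\bar A}$. By flip symmetry it is a probability density with respect to $\nu_{\bar A}$. Lemma~\ref{lem:info}(b) gives $\E[e^{\zeta(\bar A)}/Z_A(\sigma)]=1$. So, except with probability $e^{-m}$,
\begin{equation}
 \log Z_A(\sigma)\geq\zeta(\bar A)-m .
 \label{eq:share}
\end{equation}
By the count in Lemma~\ref{lem:chaining}, this holds with high probability for all the cuts in question.

Next, $Z/Z_{A^c}^\circ$ is the average of $Z_A(\cdot)$ under the free measure in $A^c$. Apply Jensen's inequality and then condition on $g_{A^\circ}$. This gives
\begin{equation*}
 \E[\log Z\mid g_{A^\circ}]\geq\E\log Z_{A^c}^\circ+\Psi_A .
\end{equation*}
Define
\begin{equation*}
 \Xi(A):=\bigl(\E[\log Z\mid g_{A^\circ}]-\E\log Z\bigr)-\bigl(\zeta(\bar A)-\E\zeta(\bar A)\bigr).
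\end{equation*}
Since $\E\log Z=\E\zeta(\bar A)+\E\zeta((A^c)^\circ)$, Lemma~\ref{lem:free} and \eqref{eq:share} yield
\begin{equation*}
 \log Z_A(\sigma)-\Psi_A\geq(c_0\lambda-3)m-\Xi(A).
\end{equation*}

It remains to check the hypotheses of Lemma~\ref{lem:chaining}. We have $\Xi(\varnothing)=0$, and $\Xi(\T)=0$ by the observation after \eqref{eq:zeta}. If $|A\triangle A'|\leq K$, then the sets of disorder variables in $\Xi(A)$ and $\Xi(A')$ differ in at most $C_*MK$ elements.

For $D\subset D'$, the difference $\E[\log Z\mid g_{D'}]-\E[\log Z\mid g_D]$ is, given $g_D$, centered and $|D'\setminus D|^{1/2}$-Lipschitz in the other variables. Passing through $A\cap A'$ shows that the first term of $\Xi$ satisfies \eqref{eq:increments}. The sums of $b_fX_f$ satisfy it because $\mu$ is $1$-log-concave. The sums of $\iota_f$ satisfy it by Lemma~\ref{lem:info}(c).
\end{proof}

\subsection{A wall makes the boundary disorder fresh}

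We now allow the two replicas to have different disorders. Let $g'$ be, on each unit, either equal to $g$ or an independent copy of it. The same convention applies to the tables $G_j$. Given $(g,g')$, let $\sigma$ and $\tau$ be independent samples for $g$ and $g'$. Primes denote objects built from $g'$.

We say that $\partial A$ is an \emph{$s$-wall} if every bond in it has an $s$-aligned end in $A^c$ and an end in $A$ that is not $s$-aligned. By Lemma~\ref{lem:shared}, the two replicas then share at most $\delta m$ blocks of $\partial A$.

\begin{proposition}
\label{prop:upper}
For every cut $A$ and every sign $s$,
\begin{equation*}
 \PP\Bigl(\partial A\text{ is an $s$-wall and }\log Z_A'(\tau)>\Psi_A'+\tfrac12c_0\lambda m\Bigr)\leq C_*e^{-c_*m}.
\end{equation*}
\end{proposition}

\begin{proof}
Condition on both disorders outside $\partial A$. Write $\omega=(\omega_{\rm in},\omega_{\rm out})\in\Omega_{\partial A}$, and let $\omega_\sigma,\omega_\tau$ be the restrictions of the two samples. There are functions $a,a'$, now deterministic, such that the law of $\omega_\sigma$ is proportional to $\exp(\lambda a+\sum_jT_j)$ and
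\begin{equation*}
 Z_A'(\omega_{\rm out})=\sum_{\omega_{\rm in}}\exp\Bigl(\lambda a'(\omega_{\rm in})+\sum_jT_j'(\omega)\Bigr).
\end{equation*}
Sums over $j$ run over the $m$ blocks of $\partial A$.

\smallskip
\noindent\emph{Step 1: Reduction to Gaussian tables.}
Except with probability $C_*e^{-c_*m}$, the following hold.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.4em]
\item $\sum_jr_j\leq2\eta m$, $\sum_jr_j'\leq2\eta m$, and $\sum_j\alpha_j'\leq(\E\alpha_1+\eta)m$.
\item Each of $\omega_\sigma$ and $\omega_\tau$ has Gibbs probability at least $e^{-3m}$.
\item $\sum_{j\in S}G_j'(\omega)\leq3\sqrt\delta\,m$ for every $\omega$ and every set $S$ of at most $\delta m$ blocks.
\end{enumerate}
Item (1) is concentration for i.i.d.\ subgaussian sums. Items (2) and (3) are union bounds over at most $4^m$ and $8^m$ possibilities. Take $\lambda_0\geq3/\eta$. Then (1) and (2) give $\omega_\sigma\in\cN_{3\eta}$, with $\cN_{3\eta}$ defined from $a$, and
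\begin{equation}
 \lambda^{-1}\log Z_A'(\tau)\leq(a'+G')(\omega_\tau)+(\E\alpha_1+4\eta)m .
 \label{eq:reduce}
\end{equation}

\smallskip
\noindent\emph{Step 2: The selection of $\omega_\sigma$ does not help $\tau$.}
For each $\omega$, let $\mathcal W(\omega)$ be the set of configurations that form an $s$-wall with it. Let $\Phi_\omega$ be the maximum of $a'+G'$ over $\mathcal W(\omega)$, computed after setting the $m$ entries $G_j'(\omega)$ to zero. On an $s$-wall, (3) gives
\begin{equation}
 (a'+G')(\omega_\tau)\leq\Phi_{\omega_\sigma}+3\sqrt\delta\,m .
 \label{eq:own}
\end{equation}

The variable $\Phi_\omega$ is a nondecreasing, $\sqrt m$-Lipschitz function of the entries not used by $\omega$. Given the entries used by $\omega$, the event $\{\omega\in\cN_{3\eta}\}$ is decreasing in the others. Harris' inequality and Gaussian concentration give
\begin{equation*}
 \PP\bigl(\Phi_\omega>\E\Phi_\omega+tm\text{ for some }\omega\in\cN_{3\eta}\bigr)\leq\E|\cN_{3\eta}|\,e^{-t^2m/2}.
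\end{equation*}
By Lemma~\ref{lem:few}, this is at most $e^{-\delta m}$ for $t:=C(\eta^{1/4}+\bar\delta^{1/2})$.

\smallskip
\noindent\emph{Step 3: The mean.}
By Jensen's inequality, restoring the deleted entries can only increase $\E\Phi_\omega$. At most $e^{\bar\delta m}$ values of $\omega_{\rm out}$ occur in $\mathcal W(\omega)$. For each of them, \eqref{eq:tables} gives
\begin{equation*}
 \E\max_{\omega_{\rm in}}(a'+G')\leq\lambda^{-1}\Psi_A'-m\,\E\alpha_1 .
\end{equation*}
Taking the maximum over these values adds at most $\sqrt{2\bar\delta}\,m$, by Gaussian concentration. Combining this with \eqref{eq:reduce} and \eqref{eq:own}, we find on an $s$-wall that
\begin{equation*}
 \log Z_A'(\tau)\leq\Psi_A'+\bigl(3\sqrt\delta+4\eta+\sqrt{2\bar\delta}+t\bigr)\lambda m .
\end{equation*}
The factor in parentheses is less than $c_0/2$ for small $\delta$ and $\eta$.
\end{proof}

\begin{proposition}[Alignment is global]
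\label{prop:global}
Let $\varepsilon>0$ and let $M$ be large. For every $L$, every bond $e$ and every cell $y$,
\begin{equation*}
 \PP(\text{for some $s$, the bond $e$ is $s$-aligned and the cell $y$ is not})\leq\varepsilon .
\end{equation*}
\end{proposition}

\begin{proof}
On this event, let $\mathcal C$ be the connected component containing $y$ of the cells that are not $s$-aligned. Let $A^c$ be the component of $\T\setminus\mathcal C$ containing $e$. Every other component of $\T\setminus\mathcal C$ is adjacent to $\mathcal C$, so $A$ is connected. Thus $A$ is a cut that separates $y$ from $e$, it has $|A^c|\geq2$, and $\partial A$ is an $s$-wall.

Apply Proposition~\ref{prop:lower} to $(g',\tau)$. Sum Proposition~\ref{prop:upper} over cuts and signs, using the count in Lemma~\ref{lem:chaining}. Outside an event whose probability vanishes as $M\to\infty$, we get $c_0\lambda-4\leq c_0\lambda/2$. This is false for $\lambda_0>8/c_0$.
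\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use $\varepsilon:=\delta/2000$ in Lemma~\ref{lem:frozen} and Proposition~\ref{prop:global}. Let $R_y$ be the overlap of the visible spins in the cell $y$, and let $R_{\rm vis}$ be its average over the cells.

\smallskip
\noindent\emph{Step 1: Two replicas usually agree.}
Take $g'=g$. By Lemmas~\ref{lem:frozen} and~\ref{lem:shared}, any given bond is aligned with tolerance $\delta'$, for some sign, with probability at least $1-2\varepsilon$. Fix a bond $e$, and let $s$ be its sign when it is aligned. For any cell $y$, apply the same fact to a bond at $y$, and use Proposition~\ref{prop:global}. We get $sR_y\geq1-2\delta'$ with probability at least $1-5\varepsilon$. Thus $\E\langle1-|R_{\rm vis}|\rangle\leq2\delta'+10\varepsilon=\delta/40$, and
\begin{equation}
 \PP(|R_{\rm vis}|\geq1-\delta/4)\geq0.9 .
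 \label{eq:agree}
\end{equation}

\smallskip
\noindent\emph{Step 2: A local change of the disorder changes the state everywhere.}
Now let $g'$ be independent of $g$ on the cell $0$ and its $2d$ bonds, and equal to $g$ elsewhere. By flip symmetry, the visible spins of $\tau$ in the cell $0$ are uniform and independent of $\sigma$. So this cell is aligned, for some sign, with probability at most $2^{1-M}e^{\bar\delta M}\leq\varepsilon$.

By Proposition~\ref{prop:global}, each bond is then aligned with probability at most $2\varepsilon$. A bond $xy$ that is aligned for neither sign has $|R_x+R_y|/2\leq1-\delta$. Therefore
\begin{equation}
 \PP(|R_{\rm vis}|\leq1-\delta/2)\geq1-4\varepsilon .
 \label{eq:disagree}
\end{equation}

\smallskip
\noindent\emph{Step 3: Both alternatives occur in one sample.}
The Gibbs measure for $g'$ has density at most $e^{2K}$ with respect to the one for $g$, where $K:=\sum_fb_f|g_f-g_f'|$. We have $K\leq K_0$ with probability at least $0.9$, for some $K_0$ independent of $L,\beta,h$. Apply Markov's inequality to \eqref{eq:agree} and \eqref{eq:disagree}. With probability at least $0.6$, two replicas with the \emph{same} disorder $g$ satisfy
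\begin{equation*}
 \langle\1_{\{|R_{\rm vis}|\geq1-\delta/4\}}\rangle\geq\tfrac12
 \quad\text{and}\quad
 \langle\1_{\{|R_{\rm vis}|\leq1-\delta/2\}}\rangle\geq\tfrac12e^{-2K_0}.
\end{equation*}
On this event, the thermal variances of $R_{\rm vis}$ and $R_{\rm vis}^2$ are bounded below, uniformly in $L$.

\smallskip
\noindent\emph{Step 4: Conclusion.}
Let $\phi_1,\ldots,\phi_n$ be $\pm1$-valued functions of the spins, with Gibbs mean $\bar\phi$ and covariance matrix $\Sigma$. The thermal variance of $n^{-1}\sum_i\phi_i(\sigma)\phi_i(\tau)$ is $n^{-2}(\|\Sigma\|_{\rm HS}^2+2\bar\phi\cdot\Sigma\bar\phi)$. It lies between $\gamma^2$ and $3\gamma$, where $\gamma:=\|\Sigma\|_{\rm HS}/n$. Enlarging the family can only increase $\|\Sigma\|_{\rm HS}$, and the visible spins form a fixed fraction of $V_L$.

Applying this to the visible spins and then to all spins proves (ii). Applying it to products of two visible spins and then to all products of two spins proves (i).

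Uniqueness of the Gibbs measure on $\cG$ is a translation-invariant event, so it has probability zero or one. Suppose it has probability one. Then the largest influence of a boundary condition at distance $r$ on a given spin tends to zero in mean as $r\to\infty$. The covariances in (ii) then tend to zero with the distance, uniformly in $L$. This contradicts (ii) and proves (iii).
\end{proof}

\appendix

\section{Proofs of technical lemmas}
\label{app:technical}

\subsection{Proof of Lemma~\ref{lem:field}}
\label{app:field}

Constants in this proof depend only on $\beta_1$. Put $\psi(z):=b^{-1}\artanh(\tanh b\tanh z)$, an increasing bijection from $\R$ onto $(-1,1)$. Then
\begin{equation*}
 \psi'(z)=\frac{\sinh2b}{b(\cosh2z+\cosh2b)}\leq1
 \quad\text{and}\quad
 a(z):=-\frac{\psi''(z)}{\psi'(z)}=\tanh(z+b)+\tanh(z-b).
\end{equation*}
Let $p_1=e^{\ell_1}$ be the density of $\psi(\beta J)$. It is smooth on $\R$ and vanishes to infinite order at $\pm1$. With $y(z):=\beta^{-2}z-a(z)$, differentiation gives
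\begin{equation*}
 \ell_1'(\psi)\,\psi'=-y
 \quad\text{and}\quad
 \ell_1''(\psi)\,\psi'^2=-y'-ya .
\end{equation*}
We have $\beta^{-2}\geq4$, $0<a'\leq2$ and $|a|\leq2$. So $y'\geq2$ and $ya\geq0$, which gives $\ell_1''\leq-2$. Also $y'+ya\leq\beta^{-2}+2|y|$, and $\psi'$ is bounded below wherever $y$ is bounded. Hence
\begin{equation}
 |\ell_1''|\leq\tfrac12\ell_1'^2+C .
 \label{eq:l1}
\end{equation}

Let $p=e^\ell$ be the density of the sum of $n$ independent variables $\xi_i$ with density $p_1$. The Pr\'ekopa--Leindler inequality gives $\ell''\leq-2/n$. Let $\E_x$ denote expectation given that the sum is $x$. Differentiating the convolution by shifting all the variables equally, and then by shifting only the first, gives
\begin{equation*}
 \ell''(x)\geq\tfrac1n\E_x\ell_1''(\xi_1)
 \quad\text{and}\quad
 \ell''(x)+\ell'(x)^2=\E_x\bigl[\ell_1''(\xi_1)+\ell_1'(\xi_1)^2\bigr].
\end{equation*}
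By \eqref{eq:l1}, the last expectation is at least $\E_x|\ell_1''(\xi_1)|-2C$. So with $w:=(\ell'^2+2C)^{1/2}$,
\begin{equation}
 |w'|\leq|\ell''|\leq w^2/n .
 \label{eq:w}
\end{equation}

The variable $\epsilon(1+\sum_i\xi_i)$ has the even density $q(x):=\frac12(p(x-1)+p(x+1))$. For $0\leq x<n-1$, put $\Delta:=\ell(x-1)-\ell(x+1)\geq0$ and $D:=\ell'(x-1)-\ell'(x+1)$. Then
\begin{equation*}
 (\log q)''(x)\leq-2/n+e^{-\Delta}D^2 .
\end{equation*}
For large $n$, \eqref{eq:w} bounds $w$ on $[-1,1]$. Hence $W:=\int_{x-1}^{x+1}w\leq\Delta+C'$. By \eqref{eq:w} again, $w\leq We^{W/n}$ on $[x-1,x+1]$, and therefore $D\leq W^2e^{W/n}/n$. It follows that $e^{-\Delta}D^2\leq C''/n^2$.

For $n-1\leq x<n+1$ we simply have $q(x)=p(x-1)/2$. Thus $(\log q)''\leq-1/n$ throughout the support once $n=n_0$ is large. Dividing the variable by $\sqrt{n_0}$ proves the lemma.

\subsection{Proof of Lemma~\ref{lem:info}}
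\label{app:info}

Let $Y_t:=tX+W_t$, where $W$ is an independent standard Brownian motion. Let $\mathsf a(t,y)$ and $\mathsf a^0(t,y)$ be the means of the laws obtained by tilting $\mu$ and $\nu$ by $e^{y\cdot x-t|x|^2/2}$. Then $B_t:=Y_t-\int_0^t\mathsf a(s,Y_s)\dd s$ is a Brownian motion in the filtration of $Y$. With $\mathsf u:=\mathsf a-\mathsf a^0$, define
\begin{equation*}
 \iota_f:=\int_0^\infty\mathsf u_f(t,Y_t)\dd B_{t,f}+\frac12\int_0^\infty\mathsf u_f(t,Y_t)^2\dd t .
\end{equation*}

The Jacobians of $\mathsf a$ and $\mathsf a^0$ in $y$ are covariance matrices bounded by $(1+t)^{-1}I$. So $\mathsf u(t,\cdot)$ is $(1+t)^{-1}$-Lipschitz.

The derivative in $x_f$ of the logarithm of \eqref{eq:planted} lies in $[0,2b_f]$. Since $\nu$ is a product measure, the same bound holds for the ratio of the $f$th marginals of the two tilted laws. The mean $\mathsf a_f$ therefore lies between $\mathsf a_f^0$ and the mean obtained after a further tilt by $e^{2b_fx_f}$. All these tilted marginals of $\nu$ have variance at most $(1+t)^{-1}$, so
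\begin{equation}
 |\mathsf u_f|\leq\frac{2b_f}{1+t}\leq\frac2{1+t}.
 \label{eq:drift}
\end{equation}
This makes $\iota_f$ well defined and gives $\E\iota_f\leq2b_f^2$. The construction respects the automorphisms of the core.

By Girsanov's theorem, $\sum_f\iota_f$ stopped at time $t$ is the log-likelihood ratio of $Y|_{[0,t]}$ between the priors $\mu$ and $\nu$. This ratio is the integral of the bounded continuous function \eqref{eq:planted} against the tilt of $\nu$, which converges to $\delta_X$. This proves (a).

Under the probability measure $e^{-\iota(D)}\dd\PP$, each coordinate $f\in D$ of $Y$ has drift $\mathsf a_f^0$, which depends only on that coordinate. So $Y_D$ has the law that it would have under the prior $\nu$. In particular $X_D=\lim_{t\to\infty}Y_{t,D}/t$ has law $\nu_D$. This proves (b).

For (c), put $\gamma_t:=|\mathsf u_D(t,Y_t)|$. It is a $1$-Lipschitz function of the $1$-log-concave vector $(X,W_t/\sqrt t)$, and $\gamma_t\leq2\sqrt K/(1+t)$ by \eqref{eq:drift}. For $1\leq r\leq K$, it follows that
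\begin{equation*}
 \|\gamma_t^2-\E\gamma_t^2\|_{L^r}\leq\frac{C\sqrt K}{1+t}\min\Bigl\{\sqrt r,\frac{\sqrt K}{1+t}\Bigr\}.
\end{equation*}
The martingale part of $\iota(D)$ has quadratic variation at most $4K$. Integrating over $t$ and writing $r=\theta^2K$, we obtain
\begin{equation*}
 \|\iota(D)-\E\iota(D)\|_{L^r}\leq CK\theta\log(e/\theta)\leq CK\theta^{4/5}.
\end{equation*}
Markov's inequality with $\theta=ca^{5/4}$ proves (c). The case $\theta^2K<1$ is covered by enlarging $C$.

\subsection{Proof of Lemma~\ref{lem:chaining}}
\label{app:chaining}

\noindent\emph{Step 1: Geometry of a cut.}
Let $A$ be a cut that separates $x$ from $y$, with $|\partial A|=n$. Join two bonds of $\partial A$ when they lie in a common plaquette, and consider the resulting classes. Each class meets every plaquette an even number of times.

If a class also meets every coordinate circle an even number of times, then it is the boundary of a set. It must then be all of $\partial A$, since $A$ and $A^c$ are connected. Otherwise it meets some coordinate circle, and hence every parallel one, an odd number of times. In that case it has at least $L$ bonds. So there is either one class or at most $n/L$ classes, and these can be joined by paths of total length at most $Cn$.

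By the isoperimetric inequality, the smaller of $A$ and $A^c$ has at most $Cn^{d/(d-1)}$ cells. It contains a point $z\in\{x,y\}$, which must lie within distance $Cn$ of $\partial A$. Thus $z$ and $\partial A$ lie in a connected subgraph with at most $Cn$ cells. This gives the count $e^{Cn}$.

\smallskip
\noindent\emph{Step 2: Coarse-graining.}
Let $A_j$ be the union of the dyadic cubes of side $2^j$ that are more than half filled by $A$, so that $A_0=A$. In a box $Q$ formed by one such cube or by two adjacent ones, the relative isoperimetric inequality reads
\begin{equation*}
 \min\{|Q\cap A|,|Q\setminus A|\}\leq C2^j\,|\{e\in\partial A:e\subset Q\}| .
\end{equation*}
Consequently $|A_j\triangle A_{j+1}|\leq C2^jn$. Moreover, at most $n_j:=Cn2^{-j(d-1)}$ faces separate a cube of $A_j$ from a cube outside it. Let $j_*$ be the first $j$ with $n_j<1$ or $2^j=L$. Then $A_{j_*}$ is $\varnothing$ or $\T$.

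For $j<j_*$, each of these faces is within distance $C2^j$ of $\partial A$. List them along a tour of the connected subgraph from Step 1, starting at $z$. Their successive displacements have total length at most $Cn$. There are at most $(Cn/n_j)^{Cn_j}$ such lists, and a list determines $A_j$ up to complementation. Since $d\geq3$, the pair $(A_j,A_{j+1})$ takes at most $\exp(C(j+1)n2^{-2j})$ values.

\smallskip
\noindent\emph{Step 3: The union bound.}
Apply \eqref{eq:increments} to each such pair with $K=C2^jn$ and $a=c2^{-11j/10}$. Choose $c$ so that the thresholds $aMK$ sum over $j$ to at most $Mn$. The probability that some pair at level $j$ exceeds its threshold is at most
\begin{equation*}
 C_*\exp\bigl(C(j+1)n2^{-2j}-c_*Mn2^{-7j/4}\bigr).
\end{equation*}
We have $2^{2j}\leq Cn$ for $j<j_*$. So for large $M$ this probability is at most $C_*\exp(-c_*Mn^{1/8})$, after decreasing $c_*$. The sum over $j\leq C\log(2n)$ and $n\geq1$ tends to zero as $M\to\infty$. Off these events, $|\Xi(A)|=|\Xi(A_0)-\Xi(A_{j_*})|\leq Mn$.

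\section{Relations to earlier work}
\label{app:relations}

The starting point of this paper is \cite{Chen}, which settles the zero-temperature structure of the SK model. Here that model is a component of a finite-dimensional one, and it enters only through \eqref{eq:Pstar}.

The log-concavity of the disorder given a sample, combined with flip symmetry, is not new. It is a main tool in \cite{ChenHoIssa,BoursierMourrat,ALMP,Franz,FPR}. In the last three papers the external field is a centered Gaussian variable. Lemma~\ref{lem:field} is our way of making the tool available in a uniform field. The process in Lemma~\ref{lem:info} is stochastic localization \cite{Eldan}, and the representation of relative entropy by a drift is due to F\"ollmer; see \cite{Lehec}. The inequality \eqref{eq:entropy-W} is of Han--Shearer type.

The coarse-graining in Lemma~\ref{lem:chaining} is that of Chalker \cite{Chalker} and Fisher, Fr\"ohlich and Spencer \cite{FFS}. Ding and Zhuang \cite{DingZhuang} showed how to combine it with a Peierls argument for the random-field Ising model. Step 1 of that lemma adapts Tim\'ar's argument \cite{Timar} to the torus.

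Chains of coupled random energy models were studied in \cite{CFP,FPRmosaic}, and the core of $\cG$ approximates a model of that kind. Simulating many-body interactions by pair interactions with \emph{designed} couplings is classical; see \cite{DeLasCuevasCubitt}. In Theorem~\ref{thm:gadget} only the graph may be designed. The use of hypercontractivity to show that a maximizer is unstable follows Chatterjee \cite{Chatterjee}.

\begin{thebibliography}{99}

\bibitem{AT} J. R. L. de Almeida and D. J. Thouless. Stability of the Sherrington--Kirkpatrick solution of a spin glass model. \emph{J. Phys. A} 11 (1978).

\bibitem{ALMP} P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi. The local overlap law for the Edwards--Anderson model in high dimension. arXiv:2612.47098.

\bibitem{AuffingerChen} A. Auffinger and W.-K. Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45 (2017).

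\bibitem{ACZ} A. Auffinger, W.-K. Chen and Q. Zeng. The SK model is infinite step replica symmetry breaking at zero temperature. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BergMaes} J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22 (1994).

\bibitem{BoursierMourrat} J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.

\bibitem{BrascampLieb} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).

\bibitem{CFP} M. Campellone, S. Franz and G. Parisi. Crossover behaviour of a one dimensional random energy model. arXiv:cond-mat/9803136.

\bibitem{Chalker} J. Chalker. On the lower critical dimensionality of the Ising model in a random field. \emph{J. Phys. C} 16 (1983).

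\bibitem{Chatterjee} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.

\bibitem{Chen} H.-B. Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032.

\bibitem{ChenHoIssa} H.-B. Chen, F.-H. Ho and V. Issa. Free energy of non-convex vector spin glasses. arXiv:2610.18744.

\bibitem{DeLasCuevasCubitt} G. De las Cuevas and T. S. Cubitt. Simple universal models capture all classical spin physics. arXiv:1406.5955.

\bibitem{DingZhuang} J. Ding and Z. Zhuang. Long range order for random field Ising and Potts models. arXiv:2110.04531.

\bibitem{EA} S. F. Edwards and P. W. Anderson. Theory of spin glasses. \emph{J. Phys. F} 5 (1975).

\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer. The Ising model in a random magnetic field. \emph{J. Stat. Phys.} 34 (1984).

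\bibitem{FisherHuse} D. S. Fisher and D. A. Huse. Equilibrium behavior of the spin-glass ordered phase. \emph{Phys. Rev. B} 38 (1988).

\bibitem{Franz} S. Franz. Phase transitions in 1D spin glass models with power law interactions with and without a random field. arXiv:2612.43423.

\bibitem{FPRmosaic} S. Franz, G. Parisi and F. Ricci-Tersenghi. Mosaic length and finite interaction-range effects in a one dimensional random energy model. arXiv:0711.4780.

\bibitem{FPR} S. Franz, G. Parisi and F. Ricci-Tersenghi. Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field. arXiv:2612.47081.

\bibitem{FranzToninelli} S. Franz and F. L. Toninelli. Finite-range spin glasses in the Kac limit: free energy and local observables. arXiv:cond-mat/0404132.

\bibitem{Lehec} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013).

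\bibitem{LopattoAT} P. Lopatto. Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model. arXiv:2604.11921.

\bibitem{LopattoFRSB} P. Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.

\bibitem{MooreBray} M. A. Moore and A. J. Bray. Disappearance of the de Almeida--Thouless line in six dimensions. arXiv:1102.1675.

\bibitem{Pei} Y. R. Pei. Positive-temperature spin-glass order on the three-dimensional Migdal--Kadanoff lattice. arXiv:2609.38220.

\bibitem{SK} D. Sherrington and S. Kirkpatrick. Solvable model of a spin-glass. \emph{Phys. Rev. Lett.} 35 (1975).

\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).

\bibitem{Toninelli} F. L. Toninelli. About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model. \emph{Europhys. Lett.} 60 (2002).

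\end{thebibliography}

\end{document}
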